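\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\hT}{\widehat{\mathcal T}}
\newcommand{\tB}{\widetilde B}
\newcommand{\tA}{\widetilde A}
\newcommand{\tK}{\widetilde K}
\newcommand{\tP}{\widetilde P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
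\newcommand{\jump}[1]{[\![#1]\!]}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Instance optimality of adaptive methods for nonlinear PDE]
{Instance Optimality of Adaptive Methods\\ for Nonlinear Partial Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we prove that the standard adaptive finite element method (AFEM), with D\"orfler marking and without coarsening, is instance optimal for every bulk parameter $\theta\in(0,1)$. Up to a constant factor in the number of elements, each mesh it produces is as good as any mesh that bisection can generate. The result holds near a regular solution of a nonlinear elliptic equation or system posed in $W^{1,p}$, $1<p<\infty$, whose linearization satisfies a uniform discrete inf-sup condition and has piecewise continuous leading coefficients. For such problems Holst, Tsogtgerel and Zhu proved convergence without a rate. No symmetry, monotonicity, energy, or quasi-orthogonality is assumed, and the conclusion appears to be new even for the Poisson equation. The proof combines a counting argument, based on the common coarsening of two meshes, with a decay estimate for the Galerkin projection on arbitrarily graded meshes. We apply the result to a semilinear equation, the steady Navier--Stokes equations, and a non-monotone quasilinear equation.
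\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}\label{sec:intro}

Adaptive finite element methods (AFEM), which go back to Babu\v ska and Rheinboldt~\cite{BR78}, repeat the steps
\begin{equation}\label{eq:loop}
\textsf{Solve}\longrightarrow\textsf{Estimate}\longrightarrow\textsf{Mark}\longrightarrow\textsf{Refine}
\end{equation}
to produce meshes $\cT_0,\cT_1,\dots$. Write $\eta_\cT$ for the error estimator of the discrete solution on a mesh $\cT$. One may ask whether $\eta_{\cT_k}$ tends to zero, and whether it does so at every algebraic rate that the best meshes allow (\emph{rate optimality}). The strongest question of this kind is whether there is a constant $C$ such that, for all $k$ and all meshes $\cT$ obtainable from $\cT_0$ by bisection,
\begin{equation}\label{eq:io}
\#\cT_k\ge C\,\#\cT\qquad\Longrightarrow\qquad\eta_{\cT_k}\le\eta_\cT .
\end{equation}
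This is \emph{instance optimality}. It compares the algorithm with the best mesh at each budget, and involves no approximation class.

For linear problems, convergence was proved by D\"orfler~\cite{Do96} and by Morin, Nochetto and Siebert~\cite{MNS02}, and for general marking strategies in~\cite{MSV08}. Rate optimality with D\"orfler's marking and a small bulk parameter $\theta$ is due to Stevenson~\cite{St07}; see also~\cite{CKNS08} and the axiomatic account~\cite{CFPP14}. Feischl~\cite{Fe22} extended it to inf-sup stable problems in Hilbert spaces. The geometry behind his result is studied in~\cite{Ga26a,FN26}, and Gantumur~\cite{Ga26b} proved rate optimality for the Poisson equation in $W^{1,p}$, again for small $\theta$. The smallness of $\theta$ cannot be removed using the usual axioms alone~\cite{DK21}. Diening and Storn~\cite{DS26} recently removed it for the Poisson equation in $H^1$, through a property they call \emph{estimator concentration}. Rate optimality of maximum marking for the Poisson equation is studied by Li~\cite{Li26}.

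The instance optimality results known to us all change the algorithm. Binev, Dahmen and DeVore~\cite{BDD04} add a coarsening step, as does the recent space-time method of~\cite{FGN26}. Diening, Kreuzer and Stevenson~\cite{DKS16} use a modified maximum strategy, whose indicators accumulate the effects of mesh completion, for the Poisson equation in the plane; see~\cite{KS16,IP21} for extensions.

For nonlinear problems, rate optimality with small $\theta$ is known for various monotone equations; cf.~\cite{BDK12,GMZ12,FFP14,BBIMP23}. A general local theory was given by Holst, Tsogtgerel and Zhu~\cite{HTZ10}. Their main result~\cite[Theorem~4.1]{HTZ10} is that~\eqref{eq:loop} converges to a solution $u$ of $F(u)=0$ in a Banach space, provided that $F'$ is Lipschitz near $u$, the linearization $F'(u)$ satisfies uniform inf-sup conditions, and the initial mesh is fine enough. It gives no rate. They obtain contraction separately, under a quasi-orthogonality assumption which they verify for scalar semilinear equations.

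In this article we prove~\eqref{eq:io} for the unmodified loop~\eqref{eq:loop}, with D\"orfler marking and \emph{any} $\theta\in(0,1)$, for nonlinear equations and systems in $W^{1,p}$, $1<p<\infty$ (Theorem~\ref{thm:main}). We keep the stability and initial mesh hypotheses of~\cite{HTZ10} and need less differentiability. We specialize their abstract setting to bisection meshes and residual-type estimators, and we ask that $F'(u)$ be a compact perturbation of an operator with piecewise continuous coefficients. This includes the three examples to which they apply their Theorem~4.1. To our knowledge, \eqref{eq:io} was not known for D\"orfler marking even for the Poisson equation and small $\theta$. Rate optimality for all $\theta$, which follows from~\eqref{eq:io}, appears to be new for nonlinear, nonsymmetric and indefinite problems, and for $p\ne2$.

There are two new arguments. The first is a way of counting marked elements. Given a competing mesh $\cT$, we compare $\cT_k$ with the common coarsening of $\cT$ and a \emph{later} adaptive mesh $\cT_{k+n}$. This charges the elements marked at step $k$ to those bisections of $\cT$ that the algorithm itself performs within the next $n$ steps, so each bisection is charged at most $n$ times. The second is a decay estimate for the Galerkin projection, across both space and scales, which we derive from the inf-sup condition. It gives estimator concentration for our whole problem class.

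The plan is as follows. Section~\ref{sec:abstract} collects the consequences of inf-sup stability that need no mesh structure. Section~\ref{sec:adaptive} describes the algorithm. In Section~\ref{sec:convergence} we state the main theorem and reduce it to estimator concentration, which is proved in Section~\ref{sec:concentration}. Section~\ref{sec:examples} contains the examples, and Section~\ref{sec:conc} records what remains open.

\section{An Abstract Stability Framework}\label{sec:abstract}

Let $X$ and $Y$ be real Banach spaces, and let $F$ map a neighborhood of $u\in X$ into $Y^*$, with $F(u)=0$. We are given a family of pairs of subspaces $X_h\subset X$, $Y_h\subset Y$ with $\dim X_h=\dim Y_h<\infty$, and we consider the Petrov--Galerkin problems
\begin{equation}\label{eq:pg}
u_h\in X_h,\qquad \ang{F(u_h),y}=0\quad\forall y\in Y_h .
\end{equation}
We make the following assumptions.
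\begin{enumerate}
\item[(H1)] There are a bounded linear operator $B:X\to Y^*$ and a nondecreasing function $\gamma$ with $\gamma(0+)=0$ such that
\[
\|F(v)-F(w)-B(v-w)\|_{Y^*}\le\gamma(t)\|v-w\|_X\quad\text{if }\|u-v\|_X,\|u-w\|_X\le t .
\]
\item[(H2)] There is $\beta>0$ such that, for every pair in the family,
\[
\beta\|x\|_X\le\sup_{0\ne y\in Y_h}\frac{\ang{Bx,y}}{\|y\|_Y}\qquad\forall x\in X_h .
\]
\item[(H3)] With $\Lambda=\|B\|/\beta$ and some $r>0$ such that $\gamma(r)\le\beta/8$, every pair satisfies $(1+\Lambda)\dist(u,X_h)\le 7r/8$.
\end{enumerate}
Condition (H1) holds with $B=F'(u)$ if $F'$ exists near $u$ and is continuous at $u$. We write $U$ for the closed ball of radius $r$ about $u$.

\subsection{A Priori Error Estimates}

By (H2) there is an operator $G_h:Y^*\to X_h$ of norm at most $1/\beta$ with $\ang{BG_hg,y}=\ang{g,y}$ for $y\in Y_h$. The \emph{Galerkin projection} $P_h=G_hB$ has norm at most $\Lambda$. The first part of the next lemma is classical; cf.~\cite{PR94,HTZ10}.

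\begin{lemma}\label{lem:apriori}
Under \textup{(H1)--(H3)}, problem~\eqref{eq:pg} has exactly one solution $u_h$ in $U$, and
\begin{equation}\label{eq:cea}
\|u-u_h\|_X\le\tfrac87(1+\Lambda)\dist(u,X_h).
\end{equation}
If $X_h\subset X_{h'}$ and $Y_h\subset Y_{h'}$, then $P_hP_{h'}=P_{h'}P_h=P_h$ and
\begin{equation}\label{eq:near}
\|u_h-P_hu_{h'}\|_X\le\tfrac18\|u_{h'}-u_h\|_X .
\end{equation}
\end{lemma}

\begin{proof}
For $v\in X_h\cap U$ put
\[
\Phi(v)=v-G_hF(v)=P_hu-G_h\big(F(v)-F(u)-B(v-u)\big).
\]
By (H1), $\Phi$ has Lipschitz constant at most $1/8$, and $\|u-\Phi(v)\|_X\le\|u-P_hu\|_X+\frac18\|u-v\|_X$. Since $\|u-P_hu\|_X\le(1+\Lambda)\dist(u,X_h)\le7r/8$, the set $X_h\cap U$ is nonempty and $\Phi$ maps it into itself. The unique fixed point is $u_h$, and it satisfies~\eqref{eq:cea}. The identities for the projections follow from nestedness. Finally, $G_hF(u_h)=G_hF(u_{h'})=0$, so
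\[
u_h-P_hu_{h'}=G_h\big(F(u_{h'})-F(u_h)-B(u_{h'}-u_h)\big),
\]
which gives~\eqref{eq:near}.
\end{proof}

\subsection{A Variation Inequality}

The next lemma replaces quasi-orthogonality. Its core is the doubling argument of Gurari\u\i\ and Gurari\u\i~\cite{GG71} and James~\cite{Ja72} for bases of Banach spaces. For quasi-orthogonality results in this spirit, see~\cite{Ga26a,Ga26b,FN26}. We give a version that tolerates the nonlinear defect~\eqref{eq:near}.

\begin{lemma}\label{lem:variation}
Let $X^*$ be uniformly convex. Let $P_0,P_1,\dots$ be projections on $X$ of norm at most $\Lambda$, and let $x_0,x_1,\ldots\in X$. Suppose that for all $j\le k$,
\[
P_jP_k=P_kP_j=P_j,\qquad \|x_j-P_jx_k\|_X\le\tfrac18\|x_k-x_j\|_X .
\]
Then there are $q\in[1,\infty)$ and $C$, depending only on $\Lambda$ and $X$, such that
\[
\sum_{k}\|x_{k+1}-x_k\|_X^q\le C\sup_{j,k}\|x_k-x_j\|_X^q .
\]
\end{lemma}

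\begin{proof}
By the \emph{width} of an interval $J$ of indices we mean the diameter of $\{x_k:k\in J\}$. We claim that a finite interval $J=[j_0,j_1]$ of width at most $\Delta>0$ splits into at most $N=N(\Lambda,X)$ intervals of width at most $\Delta/2$.

Put $z=x_{j_1}-x_{j_0}$. The hypothesis with $j=k$ gives $x_k=P_kx_k$. Hence $P_kz=P_kx_{j_1}-x_{j_0}$ and $\|x_k-x_{j_0}-P_kz\|_X\le\Delta/8$ for $k\in J$. Let $k_1=j_0$, and let $k_{i+1}$ be the first $k>k_i$ in $J$ with $\|P_kz-P_{k_i}z\|_X>\Delta/8$. The $k_i$ are the left endpoints of a partition of $J$ into intervals of width at most $\Delta/4+2\Delta/8=\Delta/2$.

To count them, put $Q_i=P_{k_{i+1}}-P_{k_i}$. Choose $f_i\in X^*$ of norm one with $\ang{f_i,Q_iz}=\|Q_iz\|_X$, and let $g_i=Q_i^*f_i$, so that $\|g_i\|\le2\Lambda$. If $a$ and $b$ are the sums of the $g_i$ over two adjacent blocks of indices, with $a$ first, then $a=P_k^*(a-b)$ for a suitable $k$. Thus $\|a\|\le\Lambda\|a-b\|$. There is therefore $\lambda=\lambda(\Lambda,X)<2$ such that
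\[
\|a+b\|\le\lambda\max\{\|a\|,\|b\|\}.
\]
Indeed, after scaling the maximum to one, either $\|a\|\le1/2$, or $\|a-b\|\ge1/(2\Lambda)$ and uniform convexity applies. By induction, a sum of $2^s$ consecutive $g_i$ has norm at most $2\Lambda\lambda^s$. Its value at $z$ exceeds $2^s\Delta/8$, while $\|z\|_X\le\Delta$. Hence $(2/\lambda)^s<16\Lambda$, and the claim follows.

Apply the claim $n$ times to a finite interval of width at most $\Delta$. We find that at most $N^n$ of the increments $\|x_{k+1}-x_k\|_X$ exceed $2^{-n}\Delta$. If $2^q=2N$, the sum of their $q$th powers is at most $\sum_{n\ge1}N^n(2^{1-n}\Delta)^q=2N\Delta^q$.
\end{proof}

\begin{corollary}\label{cor:geometric}
In the setting of Lemma~\ref{lem:variation}, let $a_k\ge0$ satisfy
\[
a_{k+1}\le\rho a_k+C_0\|x_{k+1}-x_k\|_X,\qquad \|x_k-x_j\|_X\le C_0a_j\quad(j\le k),
\]
with $0\le\rho<1$. Then $a_k\le C2^{-\alpha(k-j)}a_j$ for $j\le k$, where $C$ and $\alpha>0$ depend only on $\rho$, $C_0$, $\Lambda$ and $X$.
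\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:variation} to $\{x_k\}_{k\ge j}$, and Young's convolution inequality to the recursion. This gives $t_j:=\sum_{k\ge j}a_k^q\le C'a_j^q=C'(t_j-t_{j+1})$. Hence $a_k^q\le t_k\le(1-1/C')^{k-j}C'a_j^q$.
\end{proof}

\section{A General Adaptive Algorithm}\label{sec:adaptive}

\subsection{The Setting: Bisection Meshes and Sobolev Spaces}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. We use newest vertex bisection, starting from a triangulation that satisfies the matching condition of~\cite{St08}. Let $\cT_0$ be any conforming mesh obtained in this way, and let $\cG$ be the family of all conforming bisection refinements of $\cT_0$. We write $\cT\le\hT$ if $\hT$ refines $\cT$. Elements are closed simplices, $h_T=|T|^{1/d}$, and $h_\cS=\max_{T\in\cS}h_T$. The patch $\omega_T$ is the union of the elements that touch $T$. Constants hidden in $\lesssim$ and $\simeq$ never depend on the meshes in $\cG$ or on the iteration index.

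The meshes in $\cG$ are uniformly shape regular, so touching elements have comparable sizes and patches have bounded overlap. We use two further facts from~\cite[Sections~5--6]{St08}; see also~\cite{BDD04,CKNS08}.
\begin{enumerate}
\item[(M1)] If an element $T$ is bisected and the mesh is completed to the smallest conforming one, each new element $T'$ satisfies $h_T+\dist(T,T')\lesssim h_{T'}$.
\item[(M2)] If $\cT_{j+1}$ arises by bisecting the elements of $\cM_j\subset\cT_j$ a bounded number of times and completing, then $\#\cT_k\lesssim\#\cT_0+\sum_{j<k}\#\cM_j$.
\end{enumerate}
Let $\cI(\cT)$ be the set of simplices that are bisected on the way from $\cT_0$ to $\cT$. Then $\#\cI(\cT)=\#\cT-\#\cT_0$. The \emph{overlay} $\cT\vee\cT'$ and the \emph{common coarsening} $\cT\wedge\cT'$ are defined by
\[
\cI(\cT\vee\cT')=\cI(\cT)\cup\cI(\cT'),\qquad \cI(\cT\wedge\cT')=\cI(\cT)\cap\cI(\cT').
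\]
Each of their elements belongs to $\cT$ or to $\cT'$, and both lie in $\cG$. For the overlay see~\cite{CKNS08}. For the common coarsening, let $T\in\cT$ and $T'\in\cT'$ be two of its elements that meet. Since $T'$ is a union of elements of $\cT$, the convex set $T\cap T'$ is a union of subsimplices of $T$, and so is a single subsimplex of $T$. By symmetry it is also one of $T'$.

Fix $1<p<\infty$ with conjugate exponent $p'$, and integers $m_1\ge1$, $m_0\ge0$. We take
\[
X=W^{1,p}_0(\Omega)^{m_1}\times L^p(\Omega)^{m_0},\qquad
Y=W^{1,p'}_0(\Omega)^{m_1}\times L^{p'}(\Omega)^{m_0},
\]
and speak of \emph{Sobolev} and \emph{Lebesgue} components. Let $Dx$ collect the gradients of the Sobolev components of $x$ and the values of its Lebesgue components. The norms are $\|x\|_X=\|Dx\|_{L^p}$ and $\|y\|_Y=\|Dy\|_{L^{p'}}$. Then $X^*$ and $Y^*$ are uniformly convex, being quotients of uniformly convex Lebesgue spaces.

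Let $V(\cT)\subset X\cap Y$ consist of the continuous piecewise polynomials, with a fixed positive degree in each component. We assume (H1)--(H3) for the pairs $X_h=Y_h=V(\cT)$, $\cT\in\cG$, and write $u_\cT$ for the solution given by Lemma~\ref{lem:apriori}. Note that (H3) is a condition on $\cT_0$ alone. Our last assumption on the equation is the following.
\begin{enumerate}
\item[(H4)] $B=B_0+K$, where $K:X\to Y^*$ is compact and
\[
\ang{B_0x,y}=\int_\Omega A\,Dx\cdot Dy,
\]
with a matrix function $A$ that is uniformly continuous in the interior of each element of $\cT_0$.
\end{enumerate}
The matrix $A$ need not be symmetric or definite.

An \emph{atom} on $T\in\cT$ is a function $z$ in $X$ or $Y$ that vanishes outside $\omega_T$ and satisfies $\int_\Omega Dz=0$. The last condition is automatic for the Sobolev components, so the usual bubble functions are atoms. The local residual of the principal part is measured by
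\[
\zeta_\cT(x,T)=\sup\big\{\ang{B_0x,y}: y\in Y\text{ an atom on }T,\ \|y\|_Y\le1\big\}.
\]
For any elementwise quantity, such as $\zeta_\cT$, replacing $T$ by a set $\cS\subset\cT$ means taking the $\ell^p$ norm over $\cS$. Clearly $\zeta_\cT(x,\cT)\lesssim\|x\|_X$.

\subsection{The Algorithm: \textsf{SOLVE-ESTIMATE-MARK-REFINE}}

For $k=0,1,\dots$ the algorithm performs four steps.

\subsubsection{\textsf{SOLVE}} Compute $u_k=u_{\cT_k}$.

\subsubsection{\textsf{ESTIMATE}} Compute the indicators $\eta_{\cT_k}(u_k,T)$, $T\in\cT_k$. We suppose that $\eta_\cT(v,T)\ge0$ is defined for all $v\in V(\cT)\cap U$, and we put $\eta_\cT=\eta_\cT(u_\cT,\cT)$ and $\eta_k=\eta_{\cT_k}$. We require three properties.
\begin{enumerate}
\item[(E1)] \emph{Upper bound:} $\|u-u_\cT\|_X\lesssim\eta_\cT$.
\item[(E2)] \emph{Stability:} there is a finite nondecreasing function $\phi$ with $\phi(0+)=0$ such that, for $\cS\subset\cT$ and $v,w\in V(\cT)\cap U$,
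\begin{multline*}
\qquad|\eta_\cT(v,\cS)-\eta_\cT(w,\cS)|\lesssim\zeta_\cT(v-w,\cS)\\
+\phi\big(h_\cS+\|u-v\|_X+\|u-w\|_X\big)\|v-w\|_X .
\end{multline*}
\item[(E3)] \emph{Reduction:} there is $\rho<1$ such that, for $\cT\le\hT$ and $v\in V(\cT)\cap U$, we have $\eta_{\hT}(v,T)=\eta_\cT(v,T)$ for $T\in\cT\cap\hT$, and
\[
\eta_{\hT}(v,\hT\setminus\cT)\le\rho\,\eta_\cT(v,\cT\setminus\hT).
\]
\end{enumerate}
Section~\ref{sec:examples} verifies these for standard residual estimators. Property (E2) implies the familiar bound
\begin{equation}\label{eq:stab}
|\eta_\cT(v,\cS)-\eta_\cT(w,\cS)|\lesssim\|v-w\|_X .
\end{equation}

\subsubsection{\textsf{MARK}} Fix $0<\theta\le\theta'<1$ and $C_{\rm mark}\ge1$. Choose $\cM_k\subset\cT_k$ with
\begin{equation}\label{eq:mark}
\eta_{\cT_k}(u_k,\cM_k)\ge\theta\eta_k,\qquad
\#\cM_k\le C_{\rm mark}\min\{\#\cS:\eta_{\cT_k}(u_k,\cS)\ge\theta'\eta_k\}.
\end{equation}
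The choice $\theta'=\theta$ is D\"orfler marking with almost minimal cardinality.

\subsubsection{\textsf{REFINE}} Bisect each marked element at least once and at most a fixed number of times, and complete to the smallest conforming mesh $\cT_{k+1}$. The sets $\cM_j$, $j<k$, are disjoint subsets of $\cI(\cT_k)$, so (M2) gives
\begin{equation}\label{eq:growth}
\#\cT_{k+1}\lesssim\#\cT_k .
\end{equation}

\section{Convergence Analysis}\label{sec:convergence}

We can now state the main result.

\begin{theorem}[Instance Optimality]\label{thm:main}
Assume \textup{(H1)--(H4)} and \textup{(E1)--(E3)}, and let $0<\theta\le\theta'<1$ be arbitrary. Then there are constants $C$ and $\alpha>0$ such that
\begin{equation}\label{eq:linear}
\|u-u_k\|_X\le C\eta_k,\qquad \eta_k\le C2^{-\alpha(k-j)}\eta_j\quad(0\le j\le k),
\end{equation}
and such that, for every $k$ and every $\cT\in\cG$,
\begin{equation}\label{eq:main}
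\#\cT_k\ge C\,\#\cT\qquad\Longrightarrow\qquad\eta_k\le\eta_\cT .
\end{equation}
\end{theorem}

By~\eqref{eq:main} and~\eqref{eq:growth}, for every tolerance $\eps>0$ the first adaptive mesh with $\eta_k\le\eps$ satisfies
\[
\#\cT_k\lesssim\min\{\#\cT:\cT\in\cG,\ \eta_\cT\le\eps\},
\]
with a constant independent of $\eps$. In particular, the method attains every rate of convergence that some sequence of meshes attains. The value $\theta=1$ has to be excluded, since it forces uniform refinement whenever all indicators are positive.

The proof needs three ingredients. The first is linear convergence.

\begin{lemma}\label{lem:linear}
The estimates~\eqref{eq:linear} hold. Moreover, for $\cT\le\hT$,
\begin{equation}\label{eq:mono}
\|u-u_{\hT}\|_X+\|u_{\hT}-u_\cT\|_X+\eta_{\hT}\lesssim\eta_\cT .
\end{equation}
\end{lemma}

\begin{proof}
The first two terms in~\eqref{eq:mono} are bounded by~\eqref{eq:cea} and (E1), and then the third by~\eqref{eq:stab} and (E3). From~\eqref{eq:stab}, (E3) and~\eqref{eq:mark} we also get
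\[
\eta_{k+1}\le\big(1-(1-\rho^p)\theta^p\big)^{1/p}\eta_k+C\|u_{k+1}-u_k\|_X .
\]
By~\eqref{eq:near} and~\eqref{eq:mono}, Corollary~\ref{cor:geometric} applies with $x_k=u_k$ and $a_k=\eta_k$.
\end{proof}

The second ingredient says that the common coarsening of two good meshes is good. It is a variant of the \emph{lower diamond estimate} of~\cite{DKS16}, and its proof follows the localization of best approximation errors in~\cite{Ve16}.

\begin{lemma}\label{lem:meet}
For all $\cT,\cT'\in\cG$ we have $\eta_{\cT\wedge\cT'}\lesssim\eta_\cT+\eta_{\cT'}$.
\end{lemma}

\begin{proof}
Put $\cS=\cT\wedge\cT'$ and $e=u_\cT-u_{\cT'}$. Define a piecewise polynomial $\pi$ on $\cS$ as follows. On $Q\in\cS\cap\cT$ let $\pi=u_\cT$. Any other $Q\in\cS$ belongs to $\cT'$, and there we let $\pi=u_{\cT'}+c_Q$. Here $c_Q$ is the mean of $e$ over $Q$ in the Sobolev components, and zero in the Lebesgue components. On every element, $|D(u_\cT-\pi)|\le|De|$.

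In a Sobolev component, the jumps of $\pi$ across faces $E$ of $\cS$, including its traces on boundary faces, are those of $\pi-u_\cT$. The trace and Poincar\'e inequalities give
\[
\sum_Eh_E^{1-p}\|\jump{\pi}\|_{L^p(E)}^p\lesssim\|e\|_X^p,
\]
where $h_E$ is the diameter of $E$. In a Lebesgue component, $\pi$ jumps only across a face $E$ between some $Q\in\cS\cap\cT$ and some $Q'\in\cS\setminus\cT$, and the jump is $\pm e$. Since $\cT$ is conforming, $E$ is also a face of an element $T\in\cT$ with $T\subset Q'$. On $T$ the function $e$ is a polynomial, so $h_E\|\jump{\pi}\|_{L^p(E)}^p\lesssim\|e\|_{L^p(T)}^p$.

Now average the values of $\pi$ at the Lagrange nodes of $\cS$, setting the Sobolev components to zero at boundary nodes. This gives an element of $V(\cS)$ whose elementwise distance from $\pi$ is controlled by the scaled jumps above; see~\cite{KP03}, whose scaling argument applies to every $p$. Hence $\dist(u_\cT,V(\cS))\lesssim\|e\|_X$. By~\eqref{eq:cea} and (E1),
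\[
\|u-u_\cS\|_X\lesssim\eta_\cT+\eta_{\cT'} .
\]
Finally, (E3) and~\eqref{eq:stab} give
\[
\eta_\cS(u_\cS,\cS\cap\cT)=\eta_\cT(u_\cS,\cS\cap\cT)\le\eta_\cT+C\|u_\cT-u_\cS\|_X\lesssim\eta_\cT+\eta_{\cT'} .
\]
The same bound holds on $\cS\cap\cT'$, and $\cS\subset\cT\cup\cT'$.
\end{proof}

The third ingredient is a form of the property introduced in~\cite{DS26}. We prove it in Section~\ref{sec:concentration}.

\begin{proposition}[Estimator Concentration]\label{prop:conc}
For every $\eps>0$ there are $C_\eps$ and $\tau_\eps>0$ with the following property. If $\cT\le\hT$ and $\eta_\cT\le\tau_\eps$, then there is $\cR\subset\cT$ with
\[
\#\cR\le C_\eps\,\#(\cT\setminus\hT),\qquad
\eta_\cT(u_\cT,\cT\setminus\cR)\le\eta_{\hT}+\eps\,\eta_\cT .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to prove~\eqref{eq:main}. Put $\eps=\frac12(1-(\theta')^p)^{1/p}$. By~\eqref{eq:linear} there is $k_0$ such that $\eta_k\le\tau_\eps$ for $k\ge k_0$. Given $\cT\in\cG$ and $n\ge1$, consider the meshes
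\[
\hT_k=\cT_k\vee(\cT_{k+n}\wedge\cT).
\]
By~\eqref{eq:mono} and Lemma~\ref{lem:meet},
\[
\eta_{\hT_k}\le C_1(\eta_{k+n}+\eta_\cT),
\]
with $C_1$ independent of $k$, $n$ and $\cT$. Using~\eqref{eq:linear}, fix $n$ so that $C_1\eta_{k+n}\le\eps\eta_k/2$ for all $k$. Neither $k_0$ nor $n$ depends on $\cT$.

Let $J=\{k:\eps\eta_k>2C_1\eta_\cT\}$, and take $k\in J$ with $k\ge k_0$. Then $\eta_{\hT_k}\le\eps\eta_k$. The set $\cR$ that Proposition~\ref{prop:conc} provides for $\cT_k\le\hT_k$ satisfies $\eta_{\cT_k}(u_k,\cT_k\setminus\cR)\le2\eps\eta_k$, and so $\eta_{\cT_k}(u_k,\cR)\ge\theta'\eta_k$. Thus~\eqref{eq:mark} gives
\begin{equation}\label{eq:charge}
\#\cM_k\le C_{\rm mark}C_\eps\,\#(\cT_k\setminus\hT_k)
=C_{\rm mark}C_\eps\,\#\big(\cT_k\cap\cI(\cT_{k+n})\cap\cI(\cT)\big).
\end{equation}
Suppose a simplex is bisected in the passage from $\cT_j$ to $\cT_{j+1}$. It can belong to $\cT_k\cap\cI(\cT_{k+n})$ only if $k\le j<k+n$, which leaves at most $n$ values of $k$. Summing~\eqref{eq:charge}, we obtain
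\begin{equation}\label{eq:sum}
\sum_{k\in J,\ k\ge k_0}\#\cM_k\le n\,C_{\rm mark}C_\eps\,\#\cI(\cT).
\end{equation}

Since $\cM_k$ is nonempty for $k\in J$, the set $J$ is finite. Let $k_1$ be the first index not in $J$. By~\eqref{eq:growth}, the steps before $k_0$ mark at most a constant times $\#\cT_0$ elements, and $\#\cT_0\le\#\cT$. Hence (M2) and~\eqref{eq:sum} give $\#\cT_{k_1}\lesssim\#\cT$.

We also have $\eta_{k_1}\le2C_1\eta_\cT/\eps$. By~\eqref{eq:linear} there is $n'$, independent of $\cT$, such that $\eta_k\le\eta_\cT$ for all $k\ge k_1+n'$. By~\eqref{eq:growth}, $\#\cT_{k_1+n'}\le C'\#\cT$ with $C'$ independent of $\cT$. So~\eqref{eq:main} holds for any $C>C'$.
\end{proof}

\begin{remark}[Inexact solves]
Suppose that D\"orfler marking with parameter $\vartheta\in(0,1)$ uses some $\tilde u_k\in V(\cT_k)\cap U$ with $\|u_k-\tilde u_k\|_X\le\lambda\,\eta_{\cT_k}(\tilde u_k,\cT_k)$. If $\lambda$ is small in terms of $\vartheta$, then~\eqref{eq:stab} shows that~\eqref{eq:mark} holds with $\theta=\vartheta/2$ and $\theta'=(1+\vartheta)/2$. Theorem~\ref{thm:main} therefore applies.
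\end{remark}

\begin{remark}[Coarse initial meshes]
Suppose that the loop starts on a mesh that violates (H3), and uses any Galerkin solutions $u_k$. If $u_k\to u$, and (H2) holds on the refinements of some $\cT_j$, then (H3) holds on $\cT_j$ for large $j$, and the later iterates lie in $U$. The theorem then applies with $\cT_j$ as the initial mesh. Restricting the competitors to refinements of $\cT_j$ costs only a constant, since $\#(\cT\vee\cT_j)\le\#\cT+\#\cT_j$.
\end{remark}

\section{Estimator Concentration}\label{sec:concentration}

Refining a few elements changes the discrete solution everywhere. We must show that the resulting change in the indicators is concentrated on proportionally few elements. For the Poisson equation, \cite{DS26} deduces this from fractional Sobolev stability of the Ritz projection, and their result could replace this section in that case. We argue differently. We prove an off-diagonal decay estimate, of the kind familiar from adaptive wavelet methods~\cite{CDD01}, by applying Corollary~\ref{cor:geometric} to an auxiliary sequence of meshes.

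\subsection{Atomic Decompositions}

If $z=\sum_{T\in\cA}z_T$ is a given sum of atoms $z_T\in X$ on the elements of $\cA\subset\cT$, we write $[z]=(\sum_T\|z_T\|_X^p)^{1/p}$. For sums of atoms in $Y$ we use the exponent $p'$. By bounded overlap, $\|z\|_X\lesssim[z]$ and $\|y\|_Y\lesssim[y]$. By the duality of $\ell^p$ and $\ell^{p'}$,
\begin{equation}\label{eq:dual}
\zeta_\cT(x,\cS)=\sup\{\ang{B_0x,y}:y\text{ a sum of atoms on }\cS,\ [y]\le1\}.
\end{equation}

\begin{lemma}\label{lem:atoms}
Let $\cT\le\hT$ and $x\in V(\hT)$. Then $x=x_0+z$, where $x_0\in V(\cT)$, and $z$ is a sum of atoms on those elements of $\cT$ that touch an element of $\cT\setminus\hT$, with $[z]\lesssim\|x\|_X$. The same holds with $Y$ in place of $X$.
\end{lemma}

\begin{proof}
Let $I_\cT$ be the Scott--Zhang projection~\cite{SZ90} onto $V(\cT)$. In the Lebesgue components we take its averages over elements, so that it is locally $L^p$ stable. The function $e=x-I_\cT x$ vanishes on every element that does not touch $\cT\setminus\hT$. On each $T\in\cT$ we have
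\[
\|De\|_{L^p(T)}+h_T^{-1}\|e^{\rm Sob}\|_{L^p(T)}\lesssim\|Dx\|_{L^p(\omega_T)},
\]
where $e^{\rm Sob}$ denotes the Sobolev components.

For a vertex $a$ with hat function $\lambda_a$, put $z_a=\lambda_a(e-c_a)$. Here $c_a=0$ in the Sobolev components, and $c_a=\int\lambda_ae/\int\lambda_a$ in the Lebesgue components. Then $\int Dz_a=0$, $\sum_a\|z_a\|_X^p\lesssim\|x\|_X^p$, and $x-\sum_az_a\in V(\cT)$. If $z_a\ne0$, then $a$ is a vertex of an element on which $e\not\equiv0$, and we assign $z_a$ to one such element.
\end{proof}

Call an operator $\tB:X\to Y^*$ \emph{smooth} if
\[
\ang{\tB x,y}=\int_\Omega\tA\,Dx\cdot Dy+\ang{\tK x,y},\qquad
\ang{\tK x,y}=\sum_\nu\int_\Omega f_\nu\cdot Dx\int_\Omega g_\nu\cdot Dy,
\]
where the sum is finite, $f_\nu$ and $g_\nu$ are Lipschitz, and $\tA$ is Lipschitz in each element of $\cT_0$. The transpose of a smooth operator is smooth. For every $\delta>0$ there is a smooth $\tB$ with
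\begin{equation}\label{eq:approx}
\|A-\tA\|_{L^\infty}+\|K-\tK\|\le\delta .
\end{equation}
For $A$ this is clear. The reflexive space $Y$ has the approximation property, since $I_\cT$ tends strongly to the identity under uniform refinement. Hence so does $Y^*$, and $K$ is a norm limit of finite rank operators~\cite[Section~1.e]{LT77}. Functionals on $X$ and $Y$ can be written as integrals against $Dx$ and $Dy$, and their densities can be approximated by Lipschitz functions.

Until the end of Section~\ref{sub:decay} we fix a smooth $\tB$, and constants may depend on it. If $y$ is a sum of atoms on $\cA$, then we may subtract a constant from $g_\nu$ on each patch, which gives
\begin{equation}\label{eq:K}
|\ang{\tK x,y}|\lesssim h_\cA\|x\|_X[y]\qquad\forall x\in X .
\end{equation}

\begin{lemma}[Strengthened Cauchy Inequality]\label{lem:cauchy}
Let $\cS\le\cT$ and $x\in V(\cS)$, and let $y$ be a sum of atoms on $\cA\subset\cT$. Suppose that $h_T\le t\,h_Q$ whenever $T\in\cA$, $Q\in\cS$ and $T\subset Q$. Then
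\[
|\ang{\tB x,y}|\lesssim t^{1/p}\|x\|_X[y].
\]
\end{lemma}

\begin{proof}
We may assume $t\le1$. Since $h_\cA\lesssim t$, the term with $\tK$ is covered by~\eqref{eq:K}. Put $g=\tA\,Dx$. For $Q\in\cS$ put $M_Q=|Q|^{-1/p}\|Dx\|_{L^p(\omega_Q)}$, the patch being taken in $\cS$. Inverse estimates give $|g|\lesssim M_Q$ on $\omega_Q$ and $h_Q|\nabla g|\lesssim M_Q$ inside $Q$.

Let $T\in\cA$ lie in $Q$. If $T$ does not touch $\partial Q$, then $\omega_T\subset Q$, and $g$ is within $CtM_Q$ of a constant on $\omega_T$. The elements $T\in\cA$ in $Q$ that touch $\partial Q$ have total measure at most $Ct|Q|$, and $|g|\lesssim M_Q$ on their patches. Therefore
\[
\sum_{T\in\cA}\min_c\|g-c\|_{L^p(\omega_T)}^p\lesssim t\sum_{Q\in\cS}|Q|M_Q^p\lesssim t\|x\|_X^p .
\]
Since $\int Dy_T=0$ for each atom, H\"older's inequality completes the proof.
\end{proof}

\subsection{Decay of the Galerkin Projection}\label{sub:decay}

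Assume now that $\tB$ satisfies (H2) with $\beta/2$ in place of $\beta$, and let $\tP_\cT$ denote its Galerkin projection onto $V(\cT)$. Define
\[
s_\cT(z,y)=\ang{\tB(z-\tP_\cT z),y},\qquad
\cT[\ell]=\{T\in\cT:2^{-\ell}\le h_T<2^{1-\ell}\}\quad(\ell\in\mathbb Z).
\]
The distance between two sets of elements is the distance between their unions.

\begin{lemma}\label{lem:decay}
There is $\alpha>0$ with the following property. Let $\cT\in\cG$. Let $z\in X$ be a sum of atoms on $\cA\subset\cT[\ell]$, and let $y\in Y$ be a sum of atoms on $\cA'\subset\cT[\ell']$. Then, with $h=2^{-\ell}$ and $h'=2^{-\ell'}$,
\[
|s_\cT(z,y)|\lesssim\left(\frac{\min\{h,h'\}}{\max\{h,h'\}+\dist(\cA,\cA')}\right)^{\alpha}[z][y].
\]
\end{lemma}

\begin{proof}
The transpose of $\tB$ has the same discrete inf-sup constants as $\tB$. If $\tP'_\cT$ is its Galerkin projection, then $s_\cT(z,y)=\ang{\tB z,y-\tP_\cT'y}$. The statement is thus symmetric under exchanging $X$ and $Y$, and we may assume $h'\le h$.

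\emph{Step 1: Meshes graded towards $\cA$.} Put $H(\xi)=h+\dist(\xi,\cA)$ for $\xi\in\overline\Omega$. This function is $1$-Lipschitz, and $h\le H\lesssim1$. We construct meshes $\cU_0\le\cU_1\le\cdots$ in $\cG$ with
\begin{equation}\label{eq:U}
2^{-i}\max_QH\lesssim h_Q\le2^{-i}\min_QH\qquad\forall Q\in\cU_i .
\end{equation}
Start from $\cU_{i-1}$, or from $\cT_0$ if $i=0$. As long as some element $T$ has $h_T>2^{-i}\min_TH$, bisect it and complete the mesh. This terminates because $H\ge h$, and the result satisfies the upper bound. By (M1), an element $Q$ created in this process satisfies
\[
2^{-i}\max_QH\le2^{-i}\min_TH+C\big(h_T+\dist(T,Q)+h_Q\big)\lesssim h_Q .
\]
The other elements inherit the lower bound from $\cU_{i-1}$, or have it because they belong to $\cT_0$.

Now put $\cS_i=\cT\wedge\cU_i$, $x_i=\tP_{\cS_i}z$, $x_{-1}=0$ and $x=\tP_\cT z$. With $\rho_0=2^{-1/p}$, define
\[
a_i=\rho_0^i\|z\|_X+\sum_{l=0}^i\rho_0^{i-l}\|x_l-x_{l-1}\|_X .
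\]

\emph{Step 2: A residual bound.} Let $\cS_i\le\cT'\le\cT$, and let $w\in Y$ be a sum of atoms on elements $T$ of $\cT'$. Suppose that each of these elements contains a point $\xi_T$ with $h_T\lesssim2^{-i}H(\xi_T)$. We claim that
\begin{equation}\label{eq:res}
|\ang{\tB(z-x_i),w}|\lesssim a_i[w].
\end{equation}

Let $l\le i$. The element $Q\in\cS_l$ containing $T$ is a union of elements of $\cU_l$, so $h_Q\gtrsim2^{-l}H(\xi_T)$ by~\eqref{eq:U}. Lemma~\ref{lem:cauchy} with $t\simeq2^{l-i}$ gives
\[
|\ang{\tB(x_l-x_{l-1}),w}|\lesssim\rho_0^{i-l}\|x_l-x_{l-1}\|_X[w].
\]

It remains to show that $|\ang{\tB z,w}|\lesssim\rho_0^i\|z\|_X[w]$. Suppose first that one of the patches $\omega_T$ of $\cT'$ carrying $w$ overlaps the support of $z$ in positive measure. Then $\omega_T$ contains an element of $\cT$ that touches an element of $\cA$, and so has size comparable to $h$. Hence $H(\xi_T)\lesssim h_T\lesssim2^{-i}H(\xi_T)$. This forces $2^i\lesssim1$, and the bound follows from the boundedness of $\tB$. If there is no such overlap, then $\ang{\tB z,w}=\ang{\tK z,w}$, and we use~\eqref{eq:K} with $h_T\lesssim2^{-i}$. This proves~\eqref{eq:res}.

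\emph{Step 3: Geometric decay.} Let $v\in V(\cT)$, and write $v=v_0+w$ by Lemma~\ref{lem:atoms}, applied in $Y$ to $\cS_i\le\cT$. Each atom of $w$ sits on an element $T\in\cS_i$ that touches some $Q\in\cS_i\setminus\cT$, and such a $Q$ belongs to $\cU_i$. At a common point $\xi_T$ we have $h_T\simeq h_Q\le2^{-i}H(\xi_T)$. Galerkin orthogonality and~\eqref{eq:res} with $\cT'=\cS_i$ give
\[
|\ang{\tB(x-x_i),v}|=|\ang{\tB(z-x_i),w}|\lesssim a_i\|v\|_Y .
\]
By the inf-sup condition on $V(\cT)$,
\begin{equation}\label{eq:xxi}
\|x-x_i\|_X\lesssim a_i .
\end{equation}
For $l\ge i$ we have $x_i=\tP_{\cS_i}x_l$ and $x_l-x_i=\tP_{\cS_l}(x-x_i)$, so $\|x_l-x_i\|_X\lesssim a_i$. Moreover, $a_{i+1}=\rho_0a_i+\|x_{i+1}-x_i\|_X$. Corollary~\ref{cor:geometric} yields
\[
a_i\lesssim2^{-\alpha i}a_0\lesssim2^{-\alpha i}[z].
\]

\emph{Step 4: Conclusion.} Let $i\ge0$ be the largest integer with $2^ih'\le h+\dist(\cA,\cA')$. Then $h_T\le2^{1-i}H$ on every $T\in\cA'$. Apply~\eqref{eq:res} with $\cT'=\cT$ and $w=y$, together with~\eqref{eq:xxi}, to get
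\[
|s_\cT(z,y)|\le|\ang{\tB(z-x_i),y}|+|\ang{\tB(x_i-x),y}|\lesssim2^{-\alpha i}[z][y].\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:conc}}

If $\hT=\cT$, take $\cR=\emptyset$. Otherwise put $w=u_{\hT}-u_\cT$, so that $\|w\|_X\lesssim\eta_\cT$ by~\eqref{eq:mono}. We will choose a small $\delta\le\beta/2$, then a large $L\ge1$, and finally $\tau_\eps$. In this proof, constants that depend on $\delta$ are marked with a subscript.

Take a smooth $\tB$ satisfying~\eqref{eq:approx}. Then $\|B-\tB\|\le\delta$, so $\tB$ satisfies (H2) with $\beta/2$. Both $F(u_{\hT})$ and $F(u_\cT)$ vanish on $V(\cT)$. By (H1) and~\eqref{eq:mono}, if $\tau_\eps$ is small enough, then $|\ang{\tB w,v}|\le2\delta\|w\|_X\|v\|_Y$ for $v\in V(\cT)$. Consequently,
\begin{equation}\label{eq:Pw}
\|\tP_\cT w\|_X\le4\delta\beta^{-1}\|w\|_X .
\end{equation}
Write $w=w_0+z$ by Lemma~\ref{lem:atoms}. Here $z$ is a sum of atoms on the set $\cA$ of elements that touch $\cT\setminus\hT$, and $[z]\lesssim\|w\|_X$. Since $w_0\in V(\cT)$, we have $w-\tP_\cT w=z-\tP_\cT z$.

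Let $\cR$ consist of all $T'\in\cT$ with $h_{T'}>1/L$, together with all $T'\in\cT$ for which
\begin{equation}\label{eq:R}
\max\{h_T,h_{T'}\}+\dist(T,T')\le L\min\{h_T,h_{T'}\}\quad\text{for some }T\in\cA .
\end{equation}
There are at most $|\Omega|L^d$ elements of the first kind. For fixed $T$, the elements in~\eqref{eq:R} have size at least $h_T/L$ and lie in a ball of radius $CLh_T$. Since $\cT\setminus\hT$ is nonempty, it follows that
\[
\#\cR\lesssim L^{2d}\,\#(\cT\setminus\hT).
\]
Also $\cR\supset\cA\supset\cT\setminus\hT$, so $\cS:=\cT\setminus\cR$ is contained in $\cT\cap\hT$.

Let $y$ be a sum of atoms on $\cS$ with $[y]\le1$. By~\eqref{eq:approx}, \eqref{eq:K} and~\eqref{eq:Pw},
\[
|\ang{B_0w,y}|\le|s_\cT(z,y)|+(C\delta+C_\delta L^{-1})\|w\|_X .
\]
Split $z=\sum_\ell z_\ell$ and $y=\sum_{\ell'}y_{\ell'}$ according to the classes $\cT[\ell]$. As~\eqref{eq:R} fails for every $T'\in\cS$, Lemma~\ref{lem:decay} gives, with some $\alpha=\alpha_\delta>0$,
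\[
|s_\cT(z_\ell,y_{\ell'})|\le C_\delta\min\{2^{-|\ell-\ell'|},2/L\}^{\alpha}[z_\ell][y_{\ell'}].
\]
The sequences $([z_\ell])$ and $([y_{\ell'}])$ have $\ell^p$ and $\ell^{p'}$ norms $[z]$ and $[y]$. By the inequalities of Young and H\"older,
\[
|s_\cT(z,y)|\le C_\delta\sum_{j\in\mathbb Z}\min\{2^{-|j|},2/L\}^\alpha\,[z]\le C_\delta L^{-\alpha/2}\|w\|_X .
\]
In view of~\eqref{eq:dual}, we have shown that
\[
\zeta_\cT(w,\cS)\le\big(C\delta+C_\delta L^{-1}+C_\delta L^{-\alpha/2}\big)\|w\|_X .
\]

For $T\in\cS$, the patch of $T$ in $\hT$ is contained in its patch in $\cT$. Thus $\zeta_{\hT}(w,\cS)\le\zeta_\cT(w,\cS)$. Using (E3), and then (E2) on $\hT$, we arrive at
\[
\eta_\cT(u_\cT,\cS)=\eta_{\hT}(u_\cT,\cS)
\le\eta_{\hT}+\Big(C\delta+C_\delta L^{-1}+C_\delta L^{-\alpha/2}+C\phi(L^{-1}+C\tau_\eps)\Big)\eta_\cT .
\]
Choosing $\delta$, $L$ and $\tau_\eps$ in this order makes the bracket at most $\eps$.\qed

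\section{Examples}\label{sec:examples}

We now apply Theorem~\ref{thm:main} to the three examples of~\cite[Section~5]{HTZ10}, with elements of arbitrary fixed degree. In each case the indicators have the form
\begin{equation}\label{eq:est}
\eta_\cT(v,T)^p=h_T^p\|R(v)\|_{L^p(T)}^p+h_T\|J(v)\|_{L^p(\partial T\cap\Omega)}^p,
\end{equation}
where $R(v)$ is the element residual and $J(v)$ is the jump of the normal flux. Three standard facts shorten the verification; cf.~\cite{Vf94,Vf13}.

First, (E3) holds with $\rho=2^{-1/(dp)}$, because bisection halves the volume and $J(v)$ vanishes on faces created inside old elements. Second, (H2) and density give $\|Bx\|_{Y^*}\ge\beta\|x\|_X$ on $X$. Hence $\frac78\beta\|u-v\|_X\le\|F(v)\|_{Y^*}$ on $U$, and (E1) follows from the usual residual bound $\|F(u_\cT)\|_{Y^*}\lesssim\eta_\cT$. Third, let $A$ be constant and $x\in V(\cT)$, and let $R_0(x)$ and $J_0(x)$ be the element and jump residuals of $B_0x$ in the equations tested by the Sobolev components. These are polynomials, and bubble functions are atoms, so
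\begin{equation}\label{eq:bubble}
h_T\|R_0(x)\|_{L^p(T)}+h_T^{1/p}\|J_0(x)\|_{L^p(\partial T\cap\Omega)}\lesssim\zeta_\cT(x,T).
\end{equation}

The usual lower bound also gives $\eta_\cT\simeq\|u-u_\cT\|_X+\osc_\cT$, where $\osc_\cT$ measures the distance of the residuals in~\eqref{eq:est} from piecewise polynomials. Thus~\eqref{eq:main} implies instance optimality for the total error:
\begin{equation}\label{eq:total}
\#\cT_k\ge C\,\#\cT\quad\Longrightarrow\quad
\|u-u_k\|_X+\osc_{\cT_k}\lesssim\dist(u,V(\cT))+\osc_\cT .
\end{equation}

\begin{corollary}\label{cor:poisson}
For the Poisson equation $-\Delta u=f\in L^2(\Omega)$ in $H^1_0(\Omega)$, the estimates~\eqref{eq:main} and~\eqref{eq:total} hold in every dimension, for every polynomial degree and every $\theta\in(0,1)$. No fineness of $\cT_0$ is needed, and the constants do not depend on $f$.
\end{corollary}

\begin{proof}
Here $\beta=1$ and $\gamma=0$, so $r$ can be arbitrarily large. By~\eqref{eq:bubble}, (E2) holds with $\phi=0$. The threshold $\tau_\eps$ served only to make $\gamma$ and $\phi$ small, so we may take $k_0=0$ in the proof of Theorem~\ref{thm:main}. All remaining constants are independent of $f$.
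\end{proof}

For nonlinear problems we check (H2) with the following lemma. Part~(1) is Schatz's argument~\cite{Sc74}. Part~(2) is a discrete form of Meyers' argument~\cite{Me63}; for the Laplacian it is in~\cite{Ga26b}.

\begin{lemma}\label{lem:infsup}
\textup{(1)} Assume \textup{(H1)}. Let $B$ be injective, and let it differ by a compact operator from an operator that satisfies \textup{(H2)}. Then \textup{(H2)} and \textup{(H3)} hold once $\cT_0$ is replaced by a sufficiently fine refinement.

\textup{(2)} Let $m_1=1$ and $m_0=0$, and let $A$ be bounded and uniformly positive definite. Then $B_0$ satisfies \textup{(H2)} for all $p$ sufficiently close to $2$.
\end{lemma}

\begin{proof}
(1) If (H2) fails on arbitrarily fine meshes, there are meshes $\cS_n$ with $h_{\cS_n}\to0$ and unit vectors $x_n\in V(\cS_n)$ such that the norm of $Bx_n$ on $V(\cS_n)$ tends to zero. Every weak limit of $(x_n)$ lies in the kernel of $B$, so $x_n\rightharpoonup0$. The compact part then tends to zero in norm, which contradicts the stability of the other operator. With $\beta$ and $r$ fixed, (H3) follows by density.

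(2) For $g\in L^2(\Omega)^d$, let $Eg\in H_0^1(\Omega)$ solve $\Delta Eg=\dv g$. The map $E$ is bounded from $L^p$ to $W^{1,p}_0$ for $p$ in a neighborhood of $2$; see~\cite{Gr89}. So $\Pi=\nabla I_\cT E$ is a projection onto $\nabla V(\cT)$ that is bounded on these $L^p$, uniformly in $\cT$. The operator
\[
\cL=\Pi^*A\Pi+(1-\Pi)^*(1-\Pi)
\]
is uniformly bounded on $L^p$ for $p$ near $2$, and uniformly coercive on $L^2$. For a small fixed $t>0$, the norm of $1-t\cL$ on $L^2$ is therefore uniformly less than one. By the Riesz--Thorin theorem, the same holds on $L^p$ for $p$ close to $2$. Hence $\|\nabla x\|_{L^p}\lesssim\|\cL\nabla x\|_{L^p}=\|\Pi^*A\nabla x\|_{L^p}$ for $x\in V(\cT)$. As $\Pi$ is bounded on $L^{p'}$, this gives (H2).
\end{proof}

\subsection{Semilinear Examples: Single Equations and Systems}

\begin{example}
Consider $-\Delta u+u^\mu=f$ in $X=W^{1,p}_0(\Omega)$, where $\mu\ge2$ is an integer, $p\ge d-d/\mu$, and $f\in L^p(\Omega)$. We take $R(v)=f+\Delta v-v^\mu$ and $J(v)=\jump{\partial_nv}$.
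\end{example}

\begin{corollary}
Let $u$ be a solution at which $F'(u)$ is injective. Suppose that the Laplacian satisfies \textup{(H2)}, as it does for $p$ near $2$. If $\cT_0$ is sufficiently fine, then \eqref{eq:linear}, \eqref{eq:main} and~\eqref{eq:total} hold for every $\theta\in(0,1)$.
\end{corollary}

\begin{proof}
Since $X\hookrightarrow L^{\mu p}(\Omega)$, the map $v\mapsto v^\mu$ is a continuous polynomial from $X$ into $L^p(\Omega)$, and $L^p(\Omega)$ embeds compactly in $Y^*$. This gives (H1), and (H4) with $A$ the identity. Lemma~\ref{lem:infsup} gives (H2) and (H3). Property (E2) follows from~\eqref{eq:bubble} and the bound $h_\cS\|v^\mu-w^\mu\|_{L^p}\lesssim h_\cS\|v-w\|_X$ on $U$.
\end{proof}

\begin{example}
Consider the steady Navier--Stokes equations for $d\in\{2,3\}$, with viscosity $\nu>0$, force $\mathbf f\in L^2(\Omega)^d$, and no-slip boundary conditions. On $X=Y=H_0^1(\Omega)^d\times L^2(\Omega)$ put
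\begin{multline*}
\ang{F(\mathbf v,q),(\mathbf w,s)}=\nu(\nabla\mathbf v,\nabla\mathbf w)+((\mathbf v\cdot\nabla)\mathbf v-\mathbf f,\mathbf w)\\
-(q,\dv\mathbf w)-(\dv\mathbf v,s)-(q,1)(s,1).
\end{multline*}
Testing with $(\mathbf w,s)=(0,1)$ shows that the last term only fixes the mean of the pressure at zero. We use Taylor--Hood elements of degrees $j$ and $j-1$, with $j\ge2$, and take
\[
R(\mathbf v,q)=\mathbf f+\nu\Delta\mathbf v-(\mathbf v\cdot\nabla)\mathbf v-\nabla q,\qquad J(\mathbf v,q)=\nu\jump{\partial_n\mathbf v}.
\]
We assume that every element of $\cT_0$ has a vertex inside $\Omega$. Bisection preserves this property, and the Taylor--Hood pairs are then uniformly stable for the Stokes problem~\cite[Section~8.8]{BBF13}.
\end{example}

\begin{corollary}
Let $\nu>0$ be arbitrary, and let $u$ be a solution at which $F'(u)$ is injective. If $\cT_0$ is sufficiently fine, then \eqref{eq:linear}, \eqref{eq:main} and~\eqref{eq:total} hold for every $\theta\in(0,1)$.
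\end{corollary}

\begin{proof}
The convection term is a continuous quadratic map into $L^{3/2}(\Omega)^d$, which embeds compactly in $H^{-1}(\Omega)^d$. So (H1) holds, and (H4) holds with $B_0$ the Stokes operator. The Stokes operator together with the rank one term satisfies (H2), and Lemma~\ref{lem:infsup}(1) applies.

For (E1) we must also bound the divergence of the discrete velocity $\mathbf v$, which we do as in~\cite{BMN02}. It is a piecewise polynomial of degree $j-1$ that is orthogonal to the pressure space. Its norm is thus its distance from that space. By nodal averaging, this is bounded by the scaled jumps of $\dv\mathbf v$, and hence by those of $\partial_n\mathbf v$.

For (E2), the linear terms are covered by~\eqref{eq:bubble}. For discrete velocities $\mathbf v$ and $\mathbf w$ put $\mathbf x=\mathbf v-\mathbf w$. The inverse estimate $\|\mathbf v\|_{L^\infty(T)}\lesssim h_T^{-d/6}\|\mathbf v\|_{L^6(\Omega)}$, used also for $\mathbf x$, gives
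\[
\sum_{T\in\cS}h_T^2\|(\mathbf v\cdot\nabla)\mathbf x+(\mathbf x\cdot\nabla)\mathbf w\|_{L^2(T)}^2
\lesssim h_\cS^{2-d/3}\big(\|\mathbf v\|_{H^1}^2+\|\mathbf w\|_{H^1}^2\big)\|\mathbf x\|_{H^1}^2 .\qedhere
\]
\end{proof}

\subsection{A Quasi-Linear Example}

\begin{example}
Consider
\[
-\dv(\kappa(u)\nabla u)+\mathbf b\cdot\nabla u=f
\]
in $X=W_0^{1,p}(\Omega)$ with $p>d$. Here $\kappa\in C^2(\R)$ is bounded between positive constants, $\mathbf b\in L^\infty(\Omega)^d$ is divergence free, and $f\in L^\infty(\Omega)$. In general this operator is neither monotone nor the derivative of an energy. We take
\[
R(v)=f+\kappa(v)\Delta v+\kappa'(v)|\nabla v|^2-\mathbf b\cdot\nabla v,\qquad J(v)=\kappa(v)\jump{\partial_nv}.
\]
\end{example}

\begin{corollary}\label{cor:quasi}
Let $u\in X$ be a solution, and suppose that $-\dv(\kappa(u)\nabla\,\cdot\,)$ satisfies \textup{(H2)}. If $\cT_0$ is sufficiently fine, then \eqref{eq:linear}, \eqref{eq:main} and~\eqref{eq:total} hold for every $\theta\in(0,1)$. For $d=2$, every weak solution in $H^1_0(\Omega)$ meets both hypotheses for all $p>2$ sufficiently close to $2$.
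\end{corollary}

\begin{proof}
The embedding $X\hookrightarrow C(\overline\Omega)$ is compact. Hence $F$ is $C^1$, and (H4) holds with $A=\kappa(u)$ and
\[
\ang{Kx,y}=\int_\Omega\kappa'(u)\,x\,\nabla u\cdot\nabla y+(\mathbf b\cdot\nabla x)\,y .
\]
If $Bx=0$, then $z=\kappa(u)x$ satisfies $\int\nabla z\cdot\nabla y-z\,\mathbf c\cdot\nabla y=0$ for all $y\in H_0^1(\Omega)$, where $\mathbf c=\mathbf b/\kappa(u)$. Choose $y$ with $-\Delta y-\mathbf c\cdot\nabla y=z$, which is possible by~\cite[Theorem~8.3]{GT01}. This shows that $z=0$. So $B$ is injective, and Lemma~\ref{lem:infsup}(1) applies.

To prove (E2), let $\chi(x,T)$ be the left side of~\eqref{eq:bubble} for the Laplacian, and put $x=v-w$. Functions in $U$ are uniformly bounded, and discrete ones satisfy $h_T\|\nabla v\|_{L^\infty(T)}\lesssim h_T^{1-d/p}$. Comparing $R$ and $J$ term by term, we find
\[
|\eta_\cT(v,\cS)-\eta_\cT(w,\cS)|\lesssim\chi(x,\cS)+\big(\chi(w,\cS)+h_\cS^{1-d/p}\big)\|x\|_X .
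\]
Freeze the continuous, positive coefficient $\kappa(u)$ on each patch and use~\eqref{eq:bubble}. This gives $\chi(x,\cS)\lesssim\zeta_\cT(x,\cS)+o(1)\|x\|_X$ as $h_\cS\to0$. Inverse estimates give $\chi(w,T)\lesssim\min_c\|\nabla w-c\|_{L^p(\omega_T)}$. Approximating $\nabla u$ in $L^p$ by Lipschitz functions, we obtain $\chi(w,\cS)\lesssim\|u-w\|_X+o(1)$. Both $o(1)$ terms are uniform in the mesh, so (E2) holds.

If $d=2$, then $u\in W_0^{1,p}(\Omega)$ for some $p>2$ by Meyers' theorem in the form of~\cite{Gr89}, and Lemma~\ref{lem:infsup}(2) gives the last assertion.
\end{proof}

\section{Conclusion}\label{sec:conc}

We have shown that the standard adaptive loop with D\"orfler marking converges linearly and is instance optimal, for every bulk parameter less than one, near an inf-sup stable solution of a nonlinear elliptic problem in $W^{1,p}$. Neither coarsening nor a modification of the indicators is needed.

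Three limitations remain. First, the convergence theorem of~\cite{HTZ10} also covers maximum marking, and ours does not, because our count relies on a fixed error reduction within a bounded number of steps. We do not know whether the unmodified maximum strategy is instance optimal in this setting. Second, the theory is local: it assumes a sufficiently fine initial mesh, or else that the iterates converge to $u$. Third, the discrete inf-sup condition in $W^{1,p}$ is verified here only for $p$ near $2$. In particular, it remains a hypothesis in Corollary~\ref{cor:quasi} when $d\ge3$.

\end{document}
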